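\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{defi}{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Every Hyper-Finite Graph Has a Polynomial Partition Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an $n$-vertex graph of maximum degree $d$ that falls into components of
at most $k$ vertices when some unknown set of $\eps n$ edges is deleted. We show that
a comparable partition can be computed locally with polynomially many queries. Given
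a vertex, our algorithm returns its piece after $\poly(d,k,1/\eps)$ queries to $G$.
All answers are consistent with one partition, whose pieces have at most $k$ vertices
and which cuts $O(\sqrt{d\eps})\,n$ edges in expectation. A second algorithm cuts only
$6\eps n$ edges, and is polynomial in $k$ for fixed $d$ and $\eps$.

The bounds previously known under this hypothesis were at least exponential in $k$.
Polynomial bounds were known for minor-closed families. As a consequence,
hyper-finiteness can be tested with a number of queries polynomial in the size of the
pieces, and so can every hereditary hyper-finite property that is closed under
disjoint unions.
\end{abstract}

\section{Introduction}\label{intro}

A huge graph of bounded degree comes with a promise: deleting a small fraction of its
edges breaks it into pieces of at most $k$ vertices. We are not told which edges. We
are shown one vertex at a time and must name its piece, in such a way that all the
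answers fit together into a partition that cuts few edges. Benjamini, Schramm and
Shapira \cite{BSS} discovered that such partitions can be imitated by a local random
rule, so the work per vertex need not grow with the graph. But how does it grow with
$k$? The known general algorithms inspect a number of vertices that is exponential in
$k$, or worse. We show that a fixed power of $k$ is enough.

\subsection{Background on partition oracles}

We use the bounded degree model of Goldreich and Ron \cite{GR}. The input is a simple
graph $G=(V,E)$ with $V=[n]$ and degrees at most $d$. A {\em query} specifies a
vertex $x$ and an index $i\in[d]$, and returns the $i$-th neighbor of $x$, or reports
that there is none. The following notion is due to Hassidim, Kelner, Nguyen and Onak
\cite{HKNO}.

\begin{defi}[Partition Oracle]
A {\em $k$-partition oracle} is an algorithm with query access to $G$ and read access
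to a random seed, which is the same in all calls. Called on a vertex $x$, it returns
a set $\Pi(x)\ni x$. For every $G$ and every seed, the sets $\Pi(x)$ must form a
partition of $V$ into connected {\em pieces} of at most $k$ vertices. An edge is
{\em cut} if its ends lie in different pieces. The {\em query complexity} is the
maximum number of queries made in one call.
\end{defi}

An oracle that cuts few edges reduces many questions about $G$ to questions about a
few random pieces. This is how one estimates the independence number and similar
parameters in constant time \cite{HKNO}, and it underlies the theorem of Newman and
Sohler \cite{NS} that every property of hyper-finite graphs is testable.

\subsection{Hyper-finite graphs and the main result}

The graphs on which an oracle can hope to cut few edges are described by a definition
of Elek \cite{El}.

\begin{defi}[Hyper-Finite]
A graph on $n$ vertices is {\em $(\eps,k)$-hyper-finite} if it has a set $Z$ of at
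most $\eps n$ edges such that all components of $G-Z$ have at most $k$ vertices. A
family is {\em hyper-finite}, with {\em profile} $k(\cdot)\ge2$, if for each $\eps>0$
all its members are $(\eps,k(\eps))$-hyper-finite.
\end{defi}

Throughout, $d,k\ge2$ and $0<\eps\le1$. Logarithms are natural, and the constants
implicit in $O(\cdot)$ are absolute.

\begin{theorem}[Main Result]\label{t.main}
There is an absolute constant $C$ such that for all $d,k,\eps$ there is a
$k$-partition oracle of query complexity $O(d^5\eps^{-3}k^C)$ with the following
property. On every $(\eps,k)$-hyper-finite graph with $n$ vertices and degrees at most
$d$, the expected number of cut edges is at most $C\sqrt{d\eps}\,n$.
\end{theorem}

No relation between $k$ and $\eps$ is assumed, and the number of cut edges does not
depend on $k$. The oracle needs no preprocessing. The dependence on $k$ is optimal up
to the value of $C$; see Section~\ref{open}. The square root can be avoided if the
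exponent is allowed to depend on $d$ and $\eps$.

\begin{theorem}\label{t.linear}
For all $d,k,\eps$ there is a $k$-partition oracle of query complexity
$k^{O(d^3\log^2 d/\eps^3)}$ that cuts at most $6\eps n$ edges in expectation on every
$(\eps,k)$-hyper-finite graph with $n$ vertices and degrees at most $d$.
\end{theorem}

\subsection{Testing hereditary hyper-finite properties}

The central step in \cite{BSS} is a test for hyper-finiteness, whose query complexity
is triply exponential in $k$. Theorem~\ref{t.main} gives a polynomial test, with a
wider gap between the accepted and the rejected graphs.

\begin{corollary}\label{c.test}
With $\poly(d,k,1/\eps)$ queries one can distinguish, with probability at least $2/3$,
between graphs that are $(\eps,k)$-hyper-finite and graphs that are not
$(20C\sqrt{d\eps},k)$-hyper-finite.
\end{corollary}

A family is {\em hereditary} if it is closed under taking induced subgraphs, and
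{\em additive} if it is closed under disjoint unions.

\begin{corollary}\label{c.family}
There are absolute constants $c,C'>0$ for which the following holds. Let $\mathcal G$
be a nonempty hyper-finite family with degrees at most $d$ and profile $k(\cdot)$, and
put
$$
q=\min\Bigl\{\bigl(d\,k(c\eps^2/d)/\eps\bigr)^{C'},\ k(c\eps)^{(d/\eps)^{C'}}\Bigr\}.
$$
Each of the following tasks can be performed with $q$ queries and success probability
at least $2/3$.
\begin{enumerate}
\item[(a)] If $\mathcal G$ is hereditary and additive, distinguish its members from
graphs that need more than $\eps n$ edge changes to become members.
\item[(b)] For $G\in\mathcal G$, estimate the independence number, the matching number
or the domination number within $\eps n$.
\end{enumerate}
\end{corollary}

For example, suppose that every $s$-vertex subgraph of a member of $\mathcal G$ has a
balanced separator of size at most $f(s)$. Recursive separation, as in \cite{LT}, gives
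the profile. If $f(s)=s^{1-a}$ with $a>0$ fixed, then $q=\poly(d/\eps)$. If
$f(s)=s/(\log s)^{1+a}$, then the profile is $\exp(\poly(d/\eps))$, and so is $q$. A
bound exponential in $k$ is doubly exponential in the second case.

\subsection{Comparison to previous results}\label{compare}

The local rule of \cite{BSS}, which is a finitary form of a theorem of Schramm
\cite{Sc}, cuts $O(\eps\log(d/\eps))\,n$ edges and looks to a distance exponential in
$k$. The oracle of \cite{HKNO} for general hyper-finite graphs makes a number of
queries that is doubly exponential in $k$; see also Onak's thesis \cite{On}. As far as
we know, every published bound that is independent of $n$ and valid for all
hyper-finite graphs is at least exponential in $k$, and it has remained open whether
this is necessary.

Much more is known for minor-closed families, where $k=\poly(d/\eps)$ by the separator
theorem of \cite{AST}. Edelman, Hassidim, Nguyen and Onak \cite{EHNO} found a
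polynomial oracle for bounded tree-width. Levi and Ron \cite{LR} found a
quasi-polynomial one for every proper minor-closed family, and Kumar, Seshadhri and
Stolman \cite{KSS} found a polynomial one. Kumar, Lahiri and Seshadhri \cite{KLS} have
recently reduced the randomness it uses.

The oracle of \cite{KSS} is the closest to ours. Its clusters are level sets of random
walk distributions, and its analysis may well extend to other families with a
polynomial profile. However, a walk that is likely to stay in its piece has length
about $1/\eps$, and from such a walk the Lov\'asz--Simonovits method gives conductance
about $\sqrt{\eps\log k}$. This says nothing once $\log k\ge1/\eps$.
Theorem~\ref{t.main} has no such restriction. It also gives a short new proof of the
polynomial query bound for minor-closed families.

For finding a {\em single} small set with a small boundary, the factor $\log k$ was
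removed by Arora, Barak and Steurer \cite{ABS}, by Oveis Gharan and Trevisan \cite{OT},
and by Kwok and Lau \cite{KL}. They use longer walks, which stay in the hidden set only
with probability $k^{-O(1)}$. We borrow this idea. By itself it does not give an
oracle. The sets it finds may cover a polynomially small fraction of the graph, and
removing them and starting again creates a deep recursion.

In another direction, Yoshida \cite{Yo} constructs a partition oracle for arbitrary
bounded degree graphs, with preprocessing and query costs whose product is about $n$.

\subsection{Techniques and overview of the paper}

We follow the plan of \cite{BSS}. The unknown set $Z$ is replaced by a fractional
object that can be computed locally. A quantity that is bounded, and grows whenever the
fractional object is bad, shows that the object is good at some moment. Independent
sampling then turns it into a partition. In \cite{BSS} the fractional object consists
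of conditional probabilities given larger and larger balls, and the bounded quantity is
the variance of a martingale.

We use unit vectors instead. Each vertex starts with its own basis vector. In each
round it averages its vector with those of two distant partners, found by random walks,
and rescales the result to length one. Consider the sum of the coordinates of this
vector over the hidden piece of the vertex. It starts at $1$ and never exceeds
$\sqrt k$, and it is boosted by the rescaling whenever the partners disagree. So within
$O(\log k)$ rounds most vertices agree with their partners most of the time. Each round
triples the work, which leaves it polynomial in $k$.

With so few rounds, a small constant fraction of the vertices may still disagree with
their partners. We run the process again with shorter walks to take care of most of
these, and so on. It is essential that the runs do not call each other, since each
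level of calls would multiply the cost by a power of $k$. They interact only in the
analysis, through a weight function.

Several tools are borrowed. Averaging vectors along matchings comes from the
cut-matching game \cite{KRV}. The rounding is a form of correlated sampling
\cite{KT,MJ}. Lemma~\ref{l.smooth} is a discrete Caccioppoli inequality. The proof of
Theorem~\ref{t.linear} combines ball carving \cite{Aw} with multiplicative weights, in
the spirit of local algorithms for linear programs \cite{KMW}.

Section~\ref{s.criterion} states the rounding step and the guarantee of a single run,
Theorem~\ref{t.scale}. Section~\ref{s.proofs} derives all our results from these.
Theorem~\ref{t.scale} is proved in Section~\ref{s.scale}, and Section~\ref{open}
collects remarks and open problems.

\section{A Fractional Criterion for Local Partitioning}\label{s.criterion}

A {\em fractional labelling} assigns to each vertex $x$ a nonnegative vector $\mu_x$,
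indexed by a finite set of {\em labels}. It may depend on the seed. It has {\em mass}
at least $a$ if $\|\mu_x\|_1\ge a$ for all $x$, and its {\em boundary} is
$$
\partial\mu:=\sum_{xy\in E}\|\mu_x-\mu_y\|_1\,.
$$
A random assignment of vectors to vertices is {\em $(q,K)$-local} if, for every graph
and every seed, the vector of any vertex can be computed with $q$ queries, and each
coordinate is nonzero at no more than $K$ vertices.

\begin{proposition}\label{p.round}
Let $\mu$ be a $(q,K)$-local fractional labelling of mass at least $a>0$. Then there is
a $k$-partition oracle of query complexity $2dK(q+1)$ that cuts at most
$\eps n+\E[\partial\mu]/a$ edges in expectation on every $(\eps,k)$-hyper-finite graph.
\end{proposition}

Our labellings will be built from vectors in Euclidean space, whose norm we denote by
$\|\cdot\|$. For a function $h$ on $V$ with real or vector values, and a weight
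$\psi:V\to[0,1]$, set $\|\psi\|^2:=\sum_x\psi(x)^2$ and
\begin{align*}
D(h)&:=\sum_{xy\in E}\|h(x)-h(y)\|^2,\\
A(\psi,h)&:=\sum_{xy\in E}\bigl(\psi(x)^2+\psi(y)^2\bigr)\|h(x)-h(y)\|^2,\\
U(\psi,h)&:=\sum_{x\in V}\psi(x)^2\bigl(1-\|h(x)\|^2\bigr).
\end{align*}
Think of $\psi^2$ as the part of the graph that is still unlabelled. Then $U$ measures
how much of it is missed by $h$, and $A$ measures how fast $h$ varies on it.

\begin{theorem}\label{t.scale}
Let $0<\eta\le1$, let $\tau\ge1$ be an integer, and put
$$
T:=\tau/d^2,\qquad J:=\lceil(\log k)/\eta\rceil,\qquad N:=\lceil dT/\eta\rceil .
$$
There is a $(6\tau N3^J,N3^J)$-local random map $g:V\to\R_{\ge0}^V$ with
$\|g(x)\|\le1$ for all $x$, and with the following property. Let $Z\subset E$ be such
that the components of $G-Z$ have at most $k$ vertices, let $\psi:V\to[0,1]$ be any
fixed weight, and put
$$
R:=\eta\,\|\psi\|^2+T\bigl(D(\psi)+|Z|\bigr).
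$$
Then
$$
\E\,U(\psi,g)\le64R\qquad\text{and}\qquad\E\,A(\psi,g)\le320R/T .
$$
\end{theorem}

The map $g$ depends on neither $Z$ nor $\psi$. It works for all weights that vary
slowly on the time scale $T$. To use it, we start from $\psi=1$ and $T$ of order
$1/\eps$. The part missed by $g$ defines a new weight, of much smaller mass. This
weight varies faster than the old one, but the second estimate shows that it is still
smooth enough for a smaller $T$. We continue in this way until almost nothing is left.

\section{Most proofs}\label{s.proofs}

This section contains every proof except that of Theorem~\ref{t.scale}.

\begin{proof}[Proof of Proposition~\ref{p.round}]
Add to the seed an independent exponential variable $X_\lambda$ of mean one for each
label $\lambda$. Color $x$ by the label in the support of $\mu_x$ that minimizes
$X_\lambda/\mu_x(\lambda)$, breaking ties by a fixed order.

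Fix $\mu$ and an edge $xy$, and let $\lambda$ lie in the supports of both $\mu_x$ and
$\mu_y$. Up to ties, both ends get color $\lambda$ exactly when
$X_{\lambda'}>X_\lambda\,\theta_{\lambda'}$ for all $\lambda'\ne\lambda$, where
$$
\theta_{\lambda'}:=\max\Bigl\{\frac{\mu_x(\lambda')}{\mu_x(\lambda)},
\frac{\mu_y(\lambda')}{\mu_y(\lambda)}\Bigr\}.
$$
Since $\theta_\lambda=1$, this has probability
$$
\frac1{\sum_{\lambda'}\theta_{\lambda'}}\ \ge\
\frac{\min\{\mu_x(\lambda),\mu_y(\lambda)\}}
{\sum_{\lambda'}\max\{\mu_x(\lambda'),\mu_y(\lambda')\}}\,.
$$
Summing over $\lambda$, we see that $x$ and $y$ get different colors with probability
at most $\|\mu_x-\mu_y\|_1/a$.

A color class has at most $K$ vertices. Given $x$, the oracle finds the monochromatic
component $W$ of $x$ by breadth-first search. This takes at most $(d+1)K$ evaluations
of $\mu$ and $dK$ further queries. It then deletes from $G[W]$ the lexicographically
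first among the smallest edge sets that leave components of at most $k$ vertices, and
returns the component of $x$. The answers are consistent, because the deleted set
depends only on $G[W]$.

If $Z$ witnesses that $G$ is $(\eps,k)$-hyper-finite, the set deleted from $G[W]$ is no
larger than $Z\cap E(G[W])$. So this last step cuts at most $\eps n$ edges in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $L:=6000^2$, and let $m\ge1$ be the least integer with $L^m\ge d/\eps$. For
$1\le i\le m$, let $g_i$ be the map of Theorem~\ref{t.scale} with $\eta=1/L$ and
$\tau=\tau_i:=dL^{m-i}$. The seeds of $g_1,\dots,g_m$ are independent. The time scales
$T_i:=\tau_i/d^2$ satisfy
\begin{equation}\label{e.T}
T_{i+1}=T_i/L,\qquad \frac1{L\eps}\le T_1\le\frac1\eps\,.
\end{equation}
Define, pointwise on $V$,
$$
\psi_0:=1,\qquad F_i:=\psi_{i-1}\,g_i,\qquad
\psi_i:=\psi_{i-1}\bigl(1-\|g_i\|^2\bigr).
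$$
The labels are the pairs $(i,z)$ with $0\le i\le m$ and $z\in V$. Set
$$
\mu_x(i,z):=F_i(x)_z^2\quad(1\le i\le m),\qquad \mu_x(0,x):=\psi_m(x)^2,
$$
and $\mu_x(0,z):=0$ for $z\ne x$. We have
$$
\psi_{i-1}^2-\psi_i^2=\psi_{i-1}^2\|g_i\|^2\bigl(2-\|g_i\|^2\bigr)\le2\|F_i\|^2
$$
at every vertex, so $\mu$ has mass at least $1/2$.

To compute $\mu_x$ we need only $g_1(x),\dots,g_m(x)$. In every run $3^J\le3k^{2L}$ and
$N=O(d/\eps)$, and we have $\sum_i\tau_i\le2d^2/\eps$. Hence $\mu$ is $(q,K)$-local
with
$$
q=O(d^3\eps^{-2}k^{2L}),\qquad K=O(d\eps^{-1}k^{2L}).
$$
By Proposition~\ref{p.round}, it remains to show that
$\E[\partial\mu]=O(\sqrt{d\eps})\,n$ when $G$ is $(\eps,k)$-hyper-finite. Let $Z$
witness this, and set
$$
R_i:=\frac1L\,\E\|\psi_{i-1}\|^2+T_i\bigl(\E D(\psi_{i-1})+|Z|\bigr).
$$
Since $\psi_{i-1}$ is independent of $g_i$, we may condition on it and apply
Theorem~\ref{t.scale}. This gives
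\begin{equation}\label{e.step}
\E\|\psi_i\|^2\le\E\,U(\psi_{i-1},g_i)\le64R_i,\qquad
\E A(\psi_{i-1},g_i)\le320R_i/T_i .
\end{equation}
For an edge $xy$, since $g_i$ takes values in the unit ball,
\begin{align*}
|\psi_i(x)-\psi_i(y)|&\le|\psi_{i-1}(x)-\psi_{i-1}(y)|
 +2\psi_{i-1}(x)\|g_i(x)-g_i(y)\|,\\
\|F_i(x)-F_i(y)\|&\le|\psi_{i-1}(x)-\psi_{i-1}(y)|
 +\psi_{i-1}(x)\|g_i(x)-g_i(y)\|.
\end{align*}
Square these inequalities and sum over the edges. Using \eqref{e.step} and
$\E D(\psi_{i-1})+|Z|\le R_i/T_i$, we obtain
\begin{equation}\label{e.energy}
\E D(\psi_i)+|Z|\le2562R_i/T_i,\qquad \E D(F_i)\le642R_i/T_i .
\end{equation}
Thus, for $i<m$,
$$
R_{i+1}\le\frac{64+2562}{L}\,R_i\le\frac{R_i}{2\sqrt L}\,.
$$
Also $R_1=n/L+T_1|Z|\le2n$. Together with \eqref{e.T}, this yields
\begin{equation}\label{e.decay}
\frac{R_i}{\sqrt{T_i}}\le\frac{2n}{2^{i-1}\sqrt{T_1}}
\le\frac{4n\sqrt{L\eps}}{2^{i}}\qquad(1\le i\le m).
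\end{equation}

We now bound the boundary. For $i\ge1$, the Cauchy--Schwarz inequality shows that the
labels $(i,z)$ contribute at most
$$
\sum_{xy\in E}\|F_i(x)-F_i(y)\|\,\|F_i(x)+F_i(y)\|
\le\sqrt{2d\,D(F_i)\,\|\psi_{i-1}\|^2}
$$
to $\partial\mu$. We have $\E\|\psi_{i-1}\|^2\le LR_i$. By Cauchy--Schwarz again and
\eqref{e.energy}, the expected contribution is $O(\sqrt d\,R_i/\sqrt{T_i})$. The labels
$(0,z)$ contribute at most $d\|\psi_m\|^2$. Since $T_m=1/d$, the expectation of this is
at most $64dR_m=64\sqrt d\,R_m/\sqrt{T_m}$. Summing with \eqref{e.decay} gives
$\E[\partial\mu]=O(\sqrt{d\eps})\,n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.linear}]
Set
$$
r:=\lceil2d(\log k)/\eps\rceil,\qquad b:=d^{r+1},\qquad
H:=\lceil2d^2(\log b)/\eps^2\rceil,\qquad\alpha:=\eps/d^2 .
$$
Let $B(x)$ be the set of vertices within distance $r$ of $x$, so that $|B(x)|\le b$.
The labels are the vertices. We define probability vectors $\mu^t_x$ supported on
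$B(x)$. Let $\mu_x^0$ be uniform on $B(x)$, and let $\mu^{t+1}_x(z)$ be proportional to
$\mu^t_x(z)\exp(-\alpha\ell^t_x(z))$, where
$$
\ell^t_x(z):=\sum_{y:\,xy\in E}\sgn\bigl(\mu^t_x(z)-\mu^t_y(z)\bigr)\in[-d,d].
$$
Let $\mu$ be the average of $\mu^0,\dots,\mu^{H-1}$. It has mass one. The vector
$\mu_x$ is determined by the ball of radius $r+H$ about $x$, so $\mu$ is
$(d^{r+H+2},b)$-local. As $r+H=O(d^3\log d\log k/\eps^3)$, the query complexity given
by Proposition~\ref{p.round} is as stated. It remains to prove that
$\partial\mu\le5\eps n$.

Let $Z$ witness that $G$ is $(\eps,k)$-hyper-finite. Starting with $G-Z$, repeat the
following step. Choose a remaining vertex, and grow a ball $W$ about it in the
remaining graph until at most $\eps|W|$ edges leave $W$. Then remove $W$. While the
ball grows, each increase of the radius multiplies its size by more than $1+\eps/d$.
Since $(1+\eps/d)^r\ge k$, the radius stays below $r$. The balls form a partition that
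cuts at most $2\eps n$ edges of $G$. Let $\nu_x$ be the point mass at the center of the
ball containing $x$. Then $\nu_x$ is supported on $B(x)$, and $\partial\nu\le4\eps n$.

The regret bound for exponential weights \cite[Theorem~2.2]{CL}, rescaled to losses in
$[-d,d]$ and applied to at most $b$ experts, says that for every $x$,
$$
\frac1H\sum_{t<H}\langle\ell^t_x,\mu^t_x-\nu_x\rangle
\le\frac{\log b}{\alpha H}+\frac{\alpha d^2}2\le\eps .
$$
Grouping terms by edges, we have
$\sum_x\langle\ell^t_x,\mu^t_x\rangle=\partial\mu^t$ and
$\sum_x\langle\ell^t_x,\nu_x\rangle\le\partial\nu$. By convexity,
$\partial\mu\le H^{-1}\sum_{t<H}\partial\mu^t\le\partial\nu+\eps n\le5\eps n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.test}]
Fix a random seed for the oracle of Theorem~\ref{t.main}. If $G$ is
$(\eps,k)$-hyper-finite, then with probability at least $0.9$ at most
$10C\sqrt{d\eps}\,n$ edges are cut. If $G$ is not $(20C\sqrt{d\eps},k)$-hyper-finite,
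then more than twice this number are cut, whatever the seed. Counting the cut edges at
$O(d/\eps)$ random vertices separates the two cases with probability $0.9$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.family}]
Use Theorem~\ref{t.main} with accuracy $c\eps^2/d$, or Theorem~\ref{t.linear} with
accuracy $c\eps$. If $c$ is small enough and $G\in\mathcal G$, then with probability at
least $0.9$ the oracle cuts at most $\eps n/10$ edges.

For (a), let the cost of $x$ be $d$ if $G[\Pi(x)]\notin\mathcal G$, and otherwise the
number of cut edges at $x$. For $G\in\mathcal G$ every piece is in $\mathcal G$, so the
average cost is at most $\eps/5$ with probability $0.9$. For any $G$, deleting the cut
edges and the edges of the pieces that are not in $\mathcal G$ leaves a member of
$\mathcal G$. Hence the average cost exceeds $\eps$ if $G$ is far from $\mathcal G$. We
estimate the average from $O(d^2/\eps^2)$ random vertices.

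For (b), each of the three parameters $p$ is additive over components, and changes by
at most one when an edge is deleted. It therefore suffices to estimate the average of
$p(G[\Pi(x)])/|\Pi(x)|\in[0,1]$ over $x$, which takes $O(\eps^{-2})$ samples.
\end{proof}

\section{Proof of Theorem~\ref{t.scale}}\label{s.scale}

We need random walks that can be followed both forwards and backwards. Let every vertex
choose an index in $[d]$, uniformly and independently. Call an edge {\em active} if
each of its ends has chosen the index of the other end. The active edges form a
matching. Let $M$ be the permutation of $V$ that swaps the ends of every active edge.
Each edge is active with probability $1/d^2$, and $M(x)$ can be found with two queries.

A {\em $t$-shuffle} is a composition of $t$ independent copies of $M$. If $\pi$ is a
$t$-shuffle, then each of $\pi(x)$ and $\pi^{-1}(x)$ can be found with $2t$ queries.
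The law of $\pi(x)$ is $P^t(x,\cdot)$, where $P$ is the symmetric stochastic matrix
with $P(x,y)=1/d^2$ for $xy\in E$ and no other entries off the diagonal. Note that
$P(x,x)\ge1/2$, and that for real functions $u,v$,
\begin{equation}\label{e.form}
\langle u,(I-P)v\rangle=\frac1{d^2}\sum_{xy\in E}
\bigl(u(x)-u(y)\bigr)\bigl(v(x)-v(y)\bigr).
\end{equation}
For a vector-valued $f$ we write $Pf(x):=\sum_yP(x,y)f(y)$.

\medskip

We now define $g$. For $0\le j<J$, let $\pi_j$ be a $t_j$-shuffle, where $t_j$ is
uniform in $\{0,\dots,2\tau-1\}$. All random choices are independent. Let $f_0(x)$ be
the basis vector of $\R^V$ indexed by $x$, and put
\begin{equation}\label{e.update}
f_{j+1}(x):=\frac{v_j(x)}{\|v_j(x)\|},\qquad
v_j(x):=\tfrac12f_j(x)+\tfrac14f_j(\pi_jx)+\tfrac14f_j(\pi_j^{-1}x).
\end{equation}
By induction, $f_j(x)$ is a nonnegative unit vector whose $x$-coordinate is positive.
Choose $j^*$ uniformly in $\{0,\dots,J-1\}$ and $s^*$ uniformly in
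$\{0,\dots,\tau-1\}$. Let $\sigma_1,\dots,\sigma_N$ be independent $s^*$-shuffles, and
set
$$
g(x):=\frac1N\sum_{l=1}^Nf_{j^*}(\sigma_lx).
$$

Clearly $g(x)$ is nonnegative and $\|g(x)\|\le1$. The recursion \eqref{e.update} for
$f_j(x)$ has fewer than $3^j/2$ internal nodes, and each of them costs at most $8\tau$
queries. So $g(x)$ costs at most $6\tau N3^J$ queries. Since the $\pi_j$ are
permutations, each coordinate of $f_j$ is nonzero at no more than $3^j$ vertices. For
$g$ the corresponding bound is $N3^J$. This proves the locality statement.

Fix $Z$ and $\psi$ as in the theorem. The two estimates rest on the following lemmas.
The first takes the place of the martingale argument in \cite{BSS}, and is the only
place where $Z$ is used.

\begin{lemma}\label{l.agree}
We have
$$
\frac1{2\tau J}\sum_{j<J}\sum_{t<2\tau}\E\,U(\psi,P^tf_j)\ \le\
Q:=8\eta\|\psi\|^2+32T\bigl(D(\psi)+|Z|\bigr).
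$$
\end{lemma}

\begin{lemma}\label{l.smooth}
If $f$ assigns a unit vector to each vertex, then
$$
\frac1\tau\sum_{s<\tau}A(\psi,P^sf)\ \le\
\frac8T\cdot\frac1{2\tau}\sum_{t<2\tau}U(\psi,P^tf)+64D(\psi).
$$
\end{lemma}

Let us finish the proof of the theorem before proving the lemmas. Condition on $j^*$,
$s^*$ and $f_{j^*}$. Then $g$ has mean $h:=P^{s^*}f_{j^*}$, so
$\E\|g(x)\|^2\ge\|h(x)\|^2$. Moreover, $g(x)-g(y)$ is an average of $N$ independent,
identically distributed vectors of squared norm at most $2$. Hence
$$
\E\|g(x)-g(y)\|^2\le\|h(x)-h(y)\|^2+2/N .
$$
Now remove the conditioning. Since $U$ is nonnegative, Lemma~\ref{l.agree} gives
$$
\E\,U(\psi,g)\le\E\,U(\psi,h)\le2Q\le64R .
$$
The two lemmas and the inequality $N\ge dT/\eta$ give
$$
\E A(\psi,g)\le\frac{8Q}T+64D(\psi)+\frac{2d}N\|\psi\|^2
\le\frac{66\,\eta\|\psi\|^2}T+320\bigl(D(\psi)+|Z|\bigr)\le\frac{320R}T\,.
$$
This proves Theorem~\ref{t.scale}. \qed

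\medskip

In both of the remaining proofs we use the variance identity
\begin{equation}\label{e.var}
\sum_ip_i\|w_i\|^2-\Bigl\|\sum_ip_iw_i\Bigr\|^2=\sum_{i<i'}p_ip_{i'}\|w_i-w_{i'}\|^2,
\end{equation}
where the $w_i$ are vectors and $(p_i)$ is a probability vector.

\begin{proof}[Proof of Lemma~\ref{l.agree}]
We begin with an inequality for real numbers $a,b\ge0$ and $\rho>0$:
\begin{equation}\label{e.two}
a^2\log\frac{1+\rho}2+b^2\log\frac{1+1/\rho}2\ \ge\ -2(a-b)^2 .
\end{equation}
With $p=1/(1+\rho)$, the left side is $-a^2\log(2p)-b^2\log(2(1-p))$. By the inequality
$-\log u\ge2(1-\sqrt u)$ and Cauchy--Schwarz, this is at least
$2(a^2+b^2)-2\sqrt{2(a^4+b^4)}$. Now \eqref{e.two} follows from the identity
$$
\bigl(a^2+b^2+(a-b)^2\bigr)^2-2(a^4+b^4)=2(a-b)^4 .
$$

Let $S(x)$ be the vertex set of the component of $x$ in $G-Z$, and define
$$
m_j(x):=\sum_{z\in S(x)}f_j(x)_z,\qquad
\Phi_j:=\sum_{x\in V}\psi(x)^2\log m_j(x).
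$$
Then $m_0=1$ and $0<m_j(x)\le\sqrt k$. In particular,
\begin{equation}\label{e.range}
\Phi_J-\Phi_0\le\tfrac12\|\psi\|^2\log k .
\end{equation}

Fix $j$ and write $\pi=\pi_j$. Let $\rho(x,y):=m_j(y)/m_j(x)$ if $S(x)=S(y)$, and
$\rho(x,y):=0$ otherwise. Sum the coordinates in \eqref{e.update} over $S(x)$. As all
of them are nonnegative,
$$
\|v_j(x)\|\,\frac{m_{j+1}(x)}{m_j(x)}\ \ge\
\frac12\cdot\frac{1+\rho(x,\pi x)}2+\frac12\cdot\frac{1+\rho(x,\pi^{-1}x)}2\,.
$$
Take logarithms and use concavity. Then multiply by $\psi(x)^2$ and sum over $x$,
replacing $x$ by $\pi x$ in the terms that involve $\pi^{-1}$. We get
\begin{multline*}
\Phi_{j+1}-\Phi_j\ \ge\ \sum_x\psi(x)^2\log\frac1{\|v_j(x)\|}\\
+\frac12\sum_x\Bigl(\psi(x)^2\log\frac{1+\rho(x,\pi x)}2
+\psi(\pi x)^2\log\frac{1+\rho(\pi x,x)}2\Bigr).
\end{multline*}
If $S(x)=S(\pi x)$, the expression in parentheses is at least
$-2(\psi(x)-\psi(\pi x))^2$, by \eqref{e.two}. Otherwise it is at least $-2\log2>-2$.
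Also, \eqref{e.var} gives
$$
\log\frac1{\|v_j(x)\|}\ge\frac{1-\|v_j(x)\|^2}2\ge\frac1{16}\|f_j(x)-f_j(\pi x)\|^2 .
$$
Therefore
\begin{equation}\label{e.gain}
\frac1{16}\sum_x\psi(x)^2\|f_j(x)-f_j(\pi x)\|^2\ \le\ \Phi_{j+1}-\Phi_j+Y_j,
\end{equation}
where
$$
Y_j:=\sum_x\bigl(\psi(x)-\psi(\pi x)\bigr)^2+\bigl|\{x:S(\pi x)\ne S(x)\}\bigr| .
$$

We estimate $\E Y_j$ given $t_j=t$. The eigenvalues of $P$ lie in $[-1,1]$, where
$1-\lambda^t\le t(1-\lambda)$. So by \eqref{e.form}, the first term has expectation
$2\langle\psi,(I-P^t)\psi\rangle\le2tD(\psi)/d^2$. A vertex counted by the second term
is carried along an edge of $Z$ in one of the $t$ steps of the shuffle. The expected
number of vertices so carried in one step is $2|Z|/d^2$. Since $\E t_j<\tau$,
\begin{equation}\label{e.loss}
\E Y_j\le2T\bigl(D(\psi)+|Z|\bigr).
\end{equation}

Finally, $\pi_j$ is independent of $f_j$. Given $f_j$ and $t_j=t$,
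$$
\E\|f_j(x)-f_j(\pi x)\|^2=2-2\langle f_j(x),P^tf_j(x)\rangle\ge1-\|P^tf_j(x)\|^2 .
$$
Take expectations in \eqref{e.gain} and average over $j<J$. By \eqref{e.range} and
\eqref{e.loss}, the left side in the lemma is at most
$$
\frac{8\log k}J\,\|\psi\|^2+32T\bigl(D(\psi)+|Z|\bigr)\le Q.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.smooth}]
Write $h_s:=P^sf$ and $u_s(x):=\|h_s(x)\|^2\le1$, and abbreviate $A_s:=A(\psi,h_s)$ and
$U_s:=U(\psi,h_s)$. Apply \eqref{e.var} to the distribution $P(x,\cdot)$, keeping only
the pairs that contain $x$. As $P(x,x)\ge1/2$, this gives
$$
Pu_s(x)-u_{s+1}(x)\ge\frac1{2d^2}\sum_{y:\,xy\in E}\|h_s(x)-h_s(y)\|^2 .
$$
Multiply by $\psi(x)^2$ and sum over $x$. We obtain
$$
U_{s+1}-U_s=\langle\psi^2,u_s-u_{s+1}\rangle
\ge\frac{A_s}{2d^2}+\langle\psi^2,(I-P)u_s\rangle .
$$
For an edge $xy$ we have $|u_s(x)-u_s(y)|\le2\|h_s(x)-h_s(y)\|$, and hence
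\begin{multline*}
|\psi(x)^2-\psi(y)^2|\,|u_s(x)-u_s(y)|\\
\le8\bigl(\psi(x)-\psi(y)\bigr)^2
+\tfrac14\bigl(\psi(x)^2+\psi(y)^2\bigr)\|h_s(x)-h_s(y)\|^2 .
\end{multline*}
By \eqref{e.form}, it follows that
$$
d^2(U_{s+1}-U_s)\ge\tfrac14A_s-8D(\psi).
$$
Let $\tau\le t<2\tau$, and sum this over $s<t$. Since $U_0=0$ and each $A_s$ is
nonnegative,
$$
\frac1\tau\sum_{s<\tau}A_s\le\frac{4U_t}T+64D(\psi).
$$
Average over these $\tau$ values of $t$. The lemma follows because every $U_t$ is
nonnegative.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{open}

\begin{enumerate}

\item Some power of $k$ is unavoidable, already in Corollary~\ref{c.test}. The lower
bound of Goldreich and Ron for testing expansion \cite{GR} shows that $\Omega(\sqrt k)$
queries are needed to distinguish a random cubic graph on $2k$ vertices from the
disjoint union of two random cubic graphs on $k$ vertices. The second graph is
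$(0,k)$-hyper-finite. The first is an expander with high probability, and so is not
$(c,k)$-hyper-finite for some absolute $c>0$. Our exponent, $4L\approx1.4\cdot10^8$,
has not been optimized. What is the best exponent?

\item The only step in the oracle of Theorem~\ref{t.main} that is not computationally
efficient is the final splitting of a monochromatic component. Without it, one gets
pieces of size $O(d\eps^{-1}k^C)$ and the same bound on the cut edges, using
polynomially many operations on real numbers per call.

\item Theorem~\ref{t.main} has an absolute exponent but loses a square root, as in
Cheeger's inequality. Theorem~\ref{t.linear} loses only a constant factor, but its
exponent depends on $d$ and $\eps$. We do not know how to have both advantages.

\begin{problem}
Is there a $k$-partition oracle of query complexity $\poly(d,k,1/\eps)$ that cuts
$O(\eps n)$ edges on every $(\eps,k)$-hyper-finite graph?
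\end{problem}

\item Our seed contains independent random variables for every vertex. Can the methods
of \cite{KLS} reduce the randomness needed for general hyper-finite graphs?

\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AST}
N. Alon, P. Seymour and R. Thomas, A separator theorem for nonplanar graphs,
J. Amer. Math. Soc. 3 (1990), 801--808.

\bibitem{ABS}
S. Arora, B. Barak and D. Steurer, Subexponential algorithms for Unique Games and
related problems, Proc. of FOCS 2010.

\bibitem{Aw}
B. Awerbuch, Complexity of network synchronization, J. of the ACM 32 (1985), 804--823.

\bibitem{BSS}
I. Benjamini, O. Schramm and A. Shapira, Every minor-closed property of sparse graphs
is testable, Adv. Math. 223 (2010), 2200--2218.

\bibitem{CL}
N. Cesa-Bianchi and G. Lugosi, {\bf Prediction, Learning, and Games}, Cambridge
University Press, 2006.

\bibitem{EHNO}
A. Edelman, A. Hassidim, H. N. Nguyen and K. Onak, An efficient partitioning oracle for
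bounded-treewidth graphs, Proc. of RANDOM 2011.

\bibitem{El}
G. Elek, The combinatorial cost, Enseign. Math. 53 (2007), 225--235.

\bibitem{GR}
O. Goldreich and D. Ron, Property testing in bounded degree graphs, Algorithmica 32
(2002), 302--343.

\bibitem{HKNO}
A. Hassidim, J. A. Kelner, H. N. Nguyen and K. Onak, Local graph partitions for
approximation and testing, Proc. of FOCS 2009, 22--31.

\bibitem{KRV}
R. Khandekar, S. Rao and U. Vazirani, Graph partitioning using single commodity flows,
J. of the ACM 56 (2009).

\bibitem{KT}
J. Kleinberg and \'E. Tardos, Approximation algorithms for classification problems with
pairwise relationships: metric labeling and Markov random fields, J. of the ACM 49
(2002), 616--639.

\bibitem{KMW}
F. Kuhn, T. Moscibroda and R. Wattenhofer, The price of being near-sighted, Proc. of
SODA 2006.

\bibitem{KLS}
A. Kumar, A. Lahiri and C. Seshadhri, Reducing the randomness in partition oracles for
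bounded degree minor-free graphs, arXiv:2605.23509, 2026.

\bibitem{KSS}
A. Kumar, C. Seshadhri and A. Stolman, Random walks and forbidden minors III:
$\poly(d/\eps)$-time partition oracles for minor-free graph classes, Proc. of FOCS 2021.

\bibitem{KL}
T. C. Kwok and L. C. Lau, Finding small sparse cuts by random walk, Proc. of RANDOM 2012.

\bibitem{LR}
R. Levi and D. Ron, A quasi-polynomial time partition oracle for graphs with an
excluded minor, ACM Trans. Algorithms 11 (2015).

\bibitem{LT}
R. J. Lipton and R. E. Tarjan, Applications of a planar separator theorem, SIAM J. on
Computing 9 (1980), 615--627.

\bibitem{MJ}
R. Moulton and Y. Jiang, Maximally consistent sampling and the Jaccard index of
probability distributions, Proc. of ICDM 2018.

\bibitem{NS}
I. Newman and C. Sohler, Every property of hyperfinite graphs is testable, SIAM J. on
Computing 42 (2013), 1095--1112.

\bibitem{On}
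K. Onak, New sublinear methods in the struggle against classical problems, PhD thesis,
MIT, 2010.

\bibitem{OT}
S. Oveis Gharan and L. Trevisan, Approximating the expansion profile and almost optimal
local graph clustering, Proc. of FOCS 2012.

\bibitem{Sc}
O. Schramm, Hyperfinite graph limits, Electron. Res. Announc. Math. Sci. 15 (2008),
17--23.

\bibitem{Yo}
Y. Yoshida, Bounded-width CSPs are testable with sublinear queries in the
bounded-degree model, arXiv:2612.05371, 2026.

\end{thebibliography}
\end{document}
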